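# Morse–Smale isotopy classes of closed orientable 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A diffeomorphism of a closed orientable 3-manifold is isotopic to a Morse–Smale diffeomorphism if and only if no free homotopy class of loops grows exponentially under iteration. This settles, for orientable 3-manifolds, the Shub–Sullivan problem of determining which isotopy classes contain Morse–Smale diffeomorphisms. The Morse–Smale representative can always be chosen to have an energy function.

## 1. Introduction

A diffeomorphism is *Morse–Smale* if its nonwandering set is finite and hyperbolic, and its stable and unstable manifolds meet transversally. Which isotopy classes contain such a diffeomorphism?

### Previous results

- Shub and Sullivan [SS] reduced the question to algebraic topology in dimensions at least six, leaving the lower dimensions open. For simply connected manifolds in their range, some *power* of f is isotopic to a Morse–Smale diffeomorphism exactly when all homology eigenvalues of f are roots of unity.
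- Franks and Shub [FS] identified the remaining obstruction for f itself. By work of Lenstra [Le], it can be nonzero. Maller [Ma] studied non-simply connected manifolds of high dimension.
- On surfaces, da Rocha [Ro] proved that the criterion is subexponential growth on the fundamental group.
- Wang and Wilkinson [WW] recently obtained positive-entropy analogues of [SS], again for simply connected manifolds of dimension at least six.

In dimension three, Morse–Smale diffeomorphisms have been classified up to conjugacy [BGP], and there are structure theorems for mapping classes [JWW, CO]. To my knowledge, no characterization of the Morse–Smale isotopy classes was known.

### The result

Fix a Riemannian metric on M. Let ℓ(γ) be the infimum of the lengths of loops freely homotopic to γ. Call f *subexponential* if

$$\lim_{n\to\infty}\tfrac1n\log\bigl(1+\ell(f^n\gamma)\bigr)=0\quad\text{for every loop }\gamma .$$

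One may equivalently use the word length of conjugacy classes in π₁M. For m ≥ 1, the map f is subexponential if and only if fᵐ is.

An *energy function* for a Morse–Smale diffeomorphism is a Morse function whose critical points are exactly the periodic points and which strictly decreases along all other orbits. A Morse function is *ordered* if critical points of smaller index have smaller values.

**Theorem.** *Let f be a diffeomorphism of a closed connected orientable 3-manifold M. The following are equivalent.*

*(a) f is isotopic to a Morse–Smale diffeomorphism.*

*(b) f is homotopic to a continuous map of zero topological entropy.*

*(c) f is subexponential.*

*(d) f is isotopic to a diffeomorphism that preserves a Morse function.*

*(e) f is isotopic to a Morse–Smale diffeomorphism with an ordered energy function.*

Here M may be reducible and f may reverse orientation. No power of f is taken.

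**Corollary.** *On a closed connected orientable 3-manifold:*

1. *Whether f is isotopic to a Morse–Smale diffeomorphism depends only on its class in Out(π₁M).*
2. *If a nonzero power of f is isotopic to a Morse–Smale diffeomorphism, then so is f. Thus there is no obstruction of Franks–Shub type.*
3. *Every Morse–Smale diffeomorphism is isotopic to one with an energy function, although by Pixton [Pi] it need not have one itself.*

### Method

The starting point is the work of Grines, Laudenbach and Pochinka [GLP] on dynamically ordered energy functions. Such a function splits M into two handlebodies, one around a one-dimensional attractor and one around a repeller, separated by a product region. In [GLP] the map is fixed and the function is adjusted across product regions.

We exchange these roles: we keep the function and change the map in a product region. The middle level of an ordered function carries the whole fundamental group. So any sliding of punctures around M can be absorbed next to that level (Lemma 5). This permits an induction on connected sum decompositions, in which train tracks supply invariant spheres and geometrization supplies the base case.

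## 2. Quoted results

Everything is smooth, and isotopies need not fix the boundary. We freely use isotopy extension, uniqueness of collars and tubular neighbourhoods, and the Kupka–Smale theorem. We also use the Poincaré conjecture and the agreement of smooth and topological mapping class groups in dimensions at most three.

**(T1)** [Bo] The topological entropy of a self-map of a closed manifold is at least its exponential growth rate on π₁.

**(T2)** [Ws] For a finite group acting on a compact manifold, invariant Morse functions are dense among invariant smooth functions.

**(T3)** (Nielsen–Thurston; see [FLP], and [Wu] for nonorientable surfaces.) A diffeomorphism h of a compact surface B satisfies one of the following.

- After isotopy, h preserves a possibly empty family of disjoint two-sided curves, and its first-return map on each complementary piece is isotopic to a periodic map.
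- There is a pseudo-Anosov or Anosov piece. In this case there are r ≥ 1 and a simple closed curve c, neither contractible nor boundary parallel, such that the geometric intersection number $i(h^{rn}c,c)$ grows exponentially.

**(T4)** By geometrization, a closed orientable irreducible 3-manifold is spherical, hyperbolic, aspherical Seifert, or a torus bundle with Anosov monodromy, or else it has the following structure. A nonempty family of incompressible JSJ tori, unique up to isotopy, cuts it into hyperbolic pieces and Seifert pieces other than T²×I. Where two Seifert pieces meet, their fibre slopes differ. Moreover:

- (i) Every diffeomorphism of a closed spherical or hyperbolic manifold is isotopic to an isometry [Mc, GMT]. Every diffeomorphism of a hyperbolic piece is isotopic to a periodic map (Mostow–Prasad rigidity and [Wa]).
- (ii) Homotopic diffeomorphisms of a closed Haken or aspherical Seifert manifold are isotopic [Wa, Sc2, BO].
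- (iii) Each Seifert piece, and each closed aspherical Seifert manifold that is not flat, has a Seifert fibration that every diffeomorphism preserves up to isotopy ([Ja, VI.18], [Sc1, §3] and (ii)). For the twisted I-bundle over the Klein bottle, take the fibration over the disc with two cone points.

**(T5)** [La] A *sphere system* is a finite family of disjoint, essential, pairwise nonparallel spheres. In a closed orientable 3-manifold, two sphere systems whose components are homotopic under some bijection are ambient isotopic.

**(T6)** ([FM, §8], extending [BH].) Let $G=G_1*\dots*G_p*F_k$ be a nontrivial free product and let Φ ∈ Aut(G). Suppose that $\{[G_i]\}$ is maximal among proper Φ-invariant free factor systems. Then Φ has a train track representative. In particular, there exist:

- a nontrivial minimal simplicial metric G-tree T with finite quotient, trivial edge stabilizers, no inversions, and no valence-two vertex with trivial stabilizer;
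- a surjective piecewise linear map τ: T → T with τ(gx) = Φ(g)τ(x), which stretches every edge by the same factor λ ≥ 1;
- an element g whose translation lengths satisfy $\ell_T(\Phi^n g)=\lambda^n\ell_T(g)>0$ for all n ≥ 0.

## 3. Invariant functions

Let X be a compact manifold of dimension two or three, possibly disconnected. A diffeomorphism g is *periodic near* a set C if some positive power of g is the identity on a neighbourhood of C.

**Definition.** A pair (g, φ), consisting of a diffeomorphism of X and a smooth function on X, is *admissible* if:

- φ∘g = φ;
- g is periodic near the critical set of φ;
- φ is constant on ∂X and has positive outward derivative there.

A diffeomorphism is *good* if it is isotopic to the map g of an admissible pair.

We will prove that subexponential diffeomorphisms are good. Goodness is invariant under conjugation. We also need four elementary remarks.

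**(R1)** *Periodic maps are good.* Take an invariant metric. Let φ be a suitable function of the distance to ∂X, constant outside a collar.

**(R2)** *If the first-return maps of f on the components of X are good, then f is good.* Consider a cycle of components X₁, …, X_r. Isotope the map X_r → X₁ so that the return map on X₁ belongs to an admissible pair. Transport the function around the cycle. Finally, add constants so that different cycles have the same boundary value. The same argument applies to the property of being isotopic to a periodic map.

**(R3)** *In an admissible pair, φ may be taken to be Morse.* Choose a compact invariant neighbourhood of the critical set on which g has finite order. Approximate φ there by an invariant Morse function ψ, using (T2). Replace φ by φ + ρ(ψ − φ), where ρ is an invariant cutoff equal to 1 near the critical set. If the approximation is close enough, there are no critical points where ρ ≠ 1.

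**(R4)** *Near a regular level or the boundary, g may be taken to be a product.* In product coordinates with t = φ, we have $g(x,t)=(g_t(x),t)$. Reparametrize the path $g_t$ so that it is constant near the given level.

**Lemma 1.** *Let (g, φ) be admissible on a closed manifold, with φ Morse. Then g is isotopic to a Morse–Smale diffeomorphism with energy function φ.*

*Proof.* Let C be the critical set. Choose a metric that is g-invariant near C. Let $\xi_t$ be the negative gradient flow of φ, and put h = ξ₁∘g. Near C the map g commutes with the flow, so $h^N=\xi_N$ near C for some N. Thus C consists of hyperbolic periodic points of h. Since φ is Morse, there is κ > 0 such that

$$\varphi(h(x))\le \varphi(x)-\kappa\, d(x,C)^2\quad\text{for all }x. \tag{1}$$

Let h′ be a Kupka–Smale diffeomorphism close to h. The orbits in C persist, so after a small conjugation we have h′ = h on C. Then d(h′x, hx) ≤ ε d(x,C), with ε as small as we wish. Also |dφ| = O(d(·,C)). Hence (1) holds for h′ with κ/2 in place of κ.

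Every point outside C is therefore wandering for h′. So h′ is Morse–Smale with energy function φ. ∎

Inequality (1) also shows that φ has nondegenerate extrema on the stable and unstable manifolds, as is additionally required in [GLP].

**Lemma 2 (gluing).** *Let S ⊂ int X be a closed two-sided hypersurface with f(S) = S. Suppose that f|S is isotopic to a periodic map, and that the map induced on X cut along S is good. Then f is good.*

*Proof.* After an isotopy preserving S, we have f(x,t) = (a(x), ±t) on a neighbourhood S×[−3,3]. Here a is periodic and the sign is locally constant, so f is periodic on this neighbourhood. Identify the cut manifold with Y = X ∖ (S×(−2,2)).

Let $f_s$ be an isotopy from f|Y to the map g of an admissible pair (g, φ). By (R4) and uniqueness of collars, we may assume that near S′ = S×{±2} the isotopy is a product and φ = const − |t|. Put $b_s=f_s|S'$.

Identify the region 1 ≤ |t| ≤ 2 with S′×[1,2]. Choose θ: [1,2] → [0,1] equal to 0 near 1 and equal to 1 near 2. Extend $f_s$ over this region by

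$$(y,u)\mapsto (b_{s\theta(u)}(y),u),$$

and over |t| ≤ 1 by f. This gives an isotopy of X starting at f.

Extend φ over S×[−2,2] as an even function of t whose only critical point is t = 0. Then (f₁, φ) is admissible. ∎

**Lemma 3 (circle bundles).** *Let p: X → B be a circle bundle over a compact surface. A fibre-preserving diffeomorphism that covers a good diffeomorphism of B is good.*

*Proof.* Lift an isotopy of the base. We obtain a map g covering h, where (h, ψ) is admissible and ψ is Morse. Let D be an invariant union of small discs about the critical set C of ψ, on which h is periodic.

In a trivialization over D, write $g(x,z)=(h(x),a_x(z))$. The components of D are contractible. So there is a homotopy $a^s$ from a: D → Diff(S¹) to a locally constant map whose values are the identity or complex conjugation.

Replace $a_x$ by $a_x^{\rho(x)}$, where ρ is a cutoff supported in int D and equal to 1 near C. The new map is isotopic to g and still covers h. It is periodic near p⁻¹(C), which is the critical set of the invariant function ψ∘p. ∎

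## 4. Ordering, and sliding punctures

**Lemma 4 (ordering).** *A good diffeomorphism of a closed 3-manifold is isotopic to the map of an admissible pair (g, φ) in which φ is an ordered Morse function.*

*Proof.* Start with φ Morse and with a metric that is invariant near the critical points. After adding small invariant bump functions, distinct critical orbits have distinct values. An orbit of minima can be lowered at will, by reparametrizing φ on small sublevel balls. Likewise, maxima can be raised.

It therefore suffices to interchange two consecutive critical values c < c′, where the orbit O at level c has index 2 and the orbit O′ at level c′ has index 1. The usual rearrangement argument needs a preliminary step, because g does not preserve the gradient globally.

*Step 1: general position.* Choose a slightly below c. Let α be the union of the descending arcs of O′, down to level a. Let β be the union of the ascending arcs of O, including O itself, up to level c′. After perturbing the metric between the two levels, α ∩ β = ∅.

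The set g(α) coincides with α near O′, misses O, and is transverse to the levels away from O′. Two curves in a 3-manifold are generically disjoint. So a small φ-preserving isotopy of g, supported away from the critical points, also gives g(α) ∩ β = ∅.

*Step 2: an invariant tube.* Choose levels b < c′ < b′ very close to c′. Let D ⊂ φ⁻¹(b) be a small invariant union of discs about α ∩ φ⁻¹(b). The gradient lines descending from D to level a form a set Z ≅ D×[a,b], with second coordinate φ. If D is small, both Z and g(Z) miss β.

For y ∈ φ⁻¹[a,b] ∖ β and a ≤ t ≤ φ(y), let $\pi_t(y)$ be the point at level t on the gradient line through y. Define

$$e_s(x,t)=\pi_t\bigl(g(x,(1-s)t+sb)\bigr),\qquad (x,t)\in Z,\quad 0\le s\le1 .$$

These are level-preserving embeddings of Z that miss the critical points. They satisfy e₀ = g|Z and e₁(x,t) = (g(x),t). Moreover $e_s=g$ for t near b, because g commutes with the gradient flow there.

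The velocity field of $e_s$ is tangent to the levels. By a partition of unity, it extends to a field tangent to the levels that vanishes near the critical points and on {φ ≥ b}. Compose g with the resulting isotopy. The pair remains admissible, and now g(x,t) = (g(x),t) on Z.

*Step 3: lowering O′.* Put W = φ⁻¹[a,b′]. Let Z′ ⊂ W be the union of Z, the gradient lines ascending from D, and the ascending discs of O′. The set Z′ ∖ Z lies in the neighbourhood of O′ where g is an isometry. So g preserves Z′ and permutes its gradient lines.

Choose an invariant function μ: D → [0,1], equal to 1 near α and to 0 near ∂D. Extend it to be constant along gradient lines, equal to 1 on the ascending discs of O′, and equal to 0 outside Z′. The extension is smooth and g-invariant on W.

As in [Mi, Theorem 4.1], choose a smooth family R(·,m), for m ∈ [0,1], of increasing diffeomorphisms of [a,b′] such that:

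- each is the identity near the endpoints;
- R(·,0) is the identity;
- near c′, the map R(·,1) is a translation taking c′ below c.

Replace φ on W by R(φ,μ). The new function is invariant and has the same critical points and indices. The orbit O′ now lies below O. ∎

The next lemma is the main step. Capping off boundary spheres forgets how a diffeomorphism slides them around the manifold. The lemma shows that this information does not affect goodness.

**Lemma 5 (punctures).** *Let f be a good diffeomorphism of a closed connected orientable 3-manifold M. Suppose f preserves a finite union Δ of disjoint balls and acts on them by linear isometries in suitable coordinates. Then the restriction of f to M ∖ int Δ is good.*

*Proof.* Let P be the set of centres of the balls. Take (g, φ) from Lemma 4. Let Σ be a regular level separating the critical points of index at most 1 from those of index at least 2. It is a Heegaard surface. Hence it is connected, and π₁Σ → π₁M is onto.

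After transporting (g, φ) by a diffeomorphism isotopic to the identity, we may assume P ⊂ Σ. By (R4), we have g = k₀×id on a neighbourhood Σ×[−1,1] whose slices are regular levels.

*Moving the track into Σ.* Write E(Y) for the space of injections P → Y. By general position:

- E(Σ) is connected;
- $\pi_1E(\Sigma)\to(\pi_1\Sigma)^P$ is onto;
- $\pi_1E(M)\to(\pi_1M)^P$ is an isomorphism.

So every path in E(M) with endpoints in E(Σ) is homotopic, relative to its endpoints, into E(Σ).

Let $F_s$ be an isotopy from g to f. Its track $F_s|P$ has endpoints in E(Σ), because g(Σ) = Σ and f(P) = P. By isotopy extension in Σ, this track is homotopic relative to its endpoints to $k_s|P$, for some isotopy $k_s$ of Σ starting at k₀. In particular, k₁|P = f|P.

Prolong $k_s$, without changing it on P, until the germ of k₁ at each point of P is the identity or a fixed reflection in chosen charts. Then k₁ is periodic near P.

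*Changing the map.* Choose θ: [−1,1] → [0,1] equal to 1 near 0 and to 0 near ±1. Put

$$g_s(x,t)=(k_{s\theta(t)}(x),t)\quad\text{on }\Sigma\times[-1,1],\qquad g_s=g\quad\text{elsewhere}.$$

The pair (g₁, φ) is admissible. The map g₁ agrees with f on P and is periodic near P.

The isotopy that runs from g₁ back to g and then to f has null-homotopic track in E(M). The restriction map Diff(M) → E(M) is a fibration. So g₁ and f are isotopic through maps that agree with f on P.

*Removing balls.* Choose a metric that is g₁-invariant near P, and let Δ′ be an invariant union of small round balls about P. Using an invariant cutoff, change φ inside the region where g₁ is periodic so that φ = −d(·,P) near ∂Δ′. This gives an admissible pair on M ∖ int Δ′.

By uniqueness of tubular neighbourhoods, we may transport this pair by an isotopy fixing P so that Δ′ = Δ, with matching linear coordinates. The same theorem, with a parameter, deforms the isotopy from g₁ to f into one that preserves Δ. ∎

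## 5. Irreducible manifolds

In this section M is closed, connected, orientable and irreducible, and f is subexponential. The division into geometric cases is similar to that used for Nielsen numbers in [JWW].

**Lemma 6.** *Suppose M is aspherical. Let X be a Seifert JSJ piece of M, or M itself if M is Seifert fibred. Let F be a fibre-preserving diffeomorphism of X that is isotopic to the restriction of a positive power of f. Then F is good.*

*Proof.* The base orbifold 𝒪 has only cone singularities, and the interior of its universal cover is a plane. We may assume that F preserves a union V of fibred solid tori about the exceptional fibres. The complement of int V is a circle bundle p: X° → B, where B is 𝒪 with discs about the cone points removed. Let h be the map induced on B.

**Claim.** Let c and c′ be simple closed curves in B, neither contractible nor boundary parallel, with i = i(c,c′) ≥ 2. Suppose that a loop γ ⊂ X° projects homeomorphically onto c′. Then ℓ(γ) ≥ δi, where ℓ is measured in M and δ > 0 depends only on c.

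To prove this, isotope c′, together with γ, into minimal position with c. The lifts of c and c′ to the universal cover of 𝒪 are lines.

A lift of c meets a lift of c′ at most once. Otherwise there would be an innermost bigon. Its stabilizer consists of rotations preserving each of its two sides, so it is trivial. Its two corners have distinct images, because i ≥ 2. It would therefore project to a bigon in B, contradicting minimal position.

Now consider the preimage of the closed surface p⁻¹(c) in the universal cover $\tilde M$. Each component separates $\tilde M$, and distinct components are at distance at least some δ > 0. Since X is π₁-injective, the components of its preimage in $\tilde M$ are universal covers of X. By the preceding paragraph, a lift of γ meets each lifted surface at most once, and does so transversally.

Hence k periods of this lift cross ki distinct separating surfaces exactly once each. Their endpoints are at distance at least (ki − 1)δ. This distance is also at most kℓ(γ) + O(1). Letting k → ∞ proves the claim.

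Suppose the second alternative of (T3) held for h. Take a section γ over the curve c given there. By the claim, $\ell(F^{rn}\gamma)$ would grow exponentially, contrary to the hypothesis on f. So the first alternative holds. By (R1), (R2) and Lemma 2, the map h is good. By Lemma 3, F|X° is good.

The first-return map on a component of V preserves two distinct boundary slopes: the meridian and the regular fibre. Its boundary matrix therefore has finite order. A diffeomorphism of D²×S¹ is isotopic to a map of the form $(z,w)\mapsto(zw^k,w^{\pm1})$ or $(z,w)\mapsto(\bar zw^k,w^{\pm1})$. Such a map has the same order as its boundary matrix. So F|V and F|∂V are isotopic to periodic maps. Lemma 2, applied along ∂V, shows that F is good. ∎

**Proposition 7.** *The map f is good.*

*Proof.* We follow the cases of (T4). Every component of a compact Lie group contains an element of finite order. So an isometry of a closed manifold is good, by (R1).

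*Spherical and hyperbolic manifolds.* Apply (T4)(i).

*Aspherical Seifert manifolds that are not flat.* Apply (T4)(iii) and Lemma 6.

*Flat manifolds.* By Bieberbach's theorem and (T4)(ii), we may take f to be affine. Its linear part L preserves the translation lattice and normalizes the finite holonomy group H. A lattice vector v represents a class with ℓ = |v|. So L has spectral radius at most 1, and by Kronecker's theorem its eigenvalues are roots of unity.

If L has finite order, then ⟨H,L⟩ is finite. In that case f is an isometry of some flat metric.

Otherwise, choose m so that Lᵐ = I + N commutes with H, with N nilpotent and nonzero. Let E = im N² if N² ≠ 0, and let E = im N otherwise. In dimension three, E is a rational line, and it is invariant under H and L. The lines parallel to E descend to a Seifert fibration preserved by f. Apply Lemma 6.

*Torus bundles with Anosov monodromy A.* Here M is the quotient of ℝ²×ℝ by the translations ℤ² and the map t(x,s) = (Ax, s+1). The subgroup ℤ² is characteristic. So f acts on it by a matrix Q, and sends t to $wt^\varepsilon$, where w ∈ ℤ², ε = ±1 and $QAQ^{-1}=A^\varepsilon$.

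For any real number c, this automorphism is induced by

$$F(x,s)=(Qx+v,\ \varepsilon s+c),\qquad v=(I-A^\varepsilon)^{-1}w\in\mathbb Q^2 .$$

If ε = 1, then $Q^m=A^k$ for some m ≥ 1 and some k, because ⟨A⟩ has finite index in its centralizer in GL₂(ℤ). Take c = k/m. Then $t^{-k}F^m$ is a rational translation of the ℝ² factor.

If ε = −1, then Q interchanges the eigenlines of A, so Q² = ±I. Hence F²(x,s) = (±x + v′, s) with v′ rational.

In both cases F induces a periodic map of M. It is isotopic to f by (T4)(ii).

*The remaining case.* Isotope f to preserve the JSJ tori. Its first-return maps on the pieces are good, by (T4)(i), (T4)(iii) and Lemma 6.

The first-return map on each torus has finite order in GL₂(ℤ). Indeed, either the torus borders a hyperbolic piece, or a power of f preserves two distinct fibre slopes on it. So this map is isotopic to a periodic map. Apply (R2) and Lemma 2. ∎

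## 6. Invariant spheres

**Proposition 8.** *A subexponential diffeomorphism f of a closed connected orientable reducible 3-manifold M preserves a nonempty sphere system up to isotopy.*

*Proof.* In S¹×S² the essential sphere is unique up to isotopy. So we may assume that G = π₁M is a nontrivial free product. Let Φ ∈ Aut(G) represent f.

*Step 1: an invariant tree.* The Grushko free factor system is proper and Φ-invariant. Chains of free factor systems have bounded length, so there is a maximal proper invariant one. Take T, τ and λ from (T6).

Translation length in T is bounded by a constant times conjugacy length in G. Since f is subexponential, λ = 1.

Thus τ induces a unit-speed surjection of the finite graph T/G onto itself. By comparing total lengths, almost every point of T/G has exactly one preimage. Since G acts freely on the edges of T, it follows that τ folds no two segments. So τ is locally injective, and is therefore an isometry of the tree.

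The vertices of T are exactly the branch points and the points with nontrivial stabilizer, so τ preserves them. Hence T is equivariantly isomorphic to its twist by Φ.

*Step 2: T is dual to a sphere system.* We use Stallings' tubing argument [St]. For a finite family S of disjoint spheres in M, let $T_S$ be the tree dual to its preimage in $\tilde M$.

Start with a family that cuts M into punctured irreducible manifolds. Its vertex groups are trivial, or freely indecomposable and not infinite cyclic. So they fix vertices of T. We obtain an equivariant map $T_S\to T$ taking edges to edge paths. Replace each sphere by as many parallel copies as there are edges in its path, possibly none. Now the map takes edges to edges, and it is onto because T is minimal.

If the map is not injective, it folds two adjacent edges e and e′. They lie in different G-orbits, because T has trivial edge stabilizers and no inversions. Join the corresponding lifted spheres by an arc in their common complementary region, chosen to project to an embedded arc in M. Tube the two spheres of S together along that arc.

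The new dual tree is obtained by identifying ge with ge′ for all g ∈ G. So the map to T factors through it. The number of spheres has decreased, and after finitely many steps $T_S\cong T$.

The tree T has no leaves and no valence-two vertices with trivial stabilizer. So the spheres are essential and pairwise nonparallel.

*Step 3: the system is invariant.* By Step 1, both S and f(S) have dual tree T. Let $u,u':\tilde M\to T$ be the corresponding equivariant collapse maps. Under u and u′, the lifted spheres of S and f(S) respectively are the preimages of the midpoints of edges.

Let K be a compact set whose translates cover $\tilde M$. Then u(K) ∪ u′(K) lies in a finite subtree. Since edge stabilizers are trivial, only finitely many translates of that subtree contain a given edge e.

Take a half-tree bounded by the midpoint of e. By the preceding paragraph, its preimages under u and u′ differ by a relatively compact set. Their boundary spheres are therefore homologous in $\tilde M$, and hence homotopic by the Hurewicz theorem. By (T5), f(S) is isotopic to S. ∎

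## 7. Proof of the Theorem

We first show that **every subexponential f is good**, by induction on the rank (minimal number of generators) of π₁M. Proposition 7 covers irreducible M, which includes the case of rank zero.

Let M be reducible. By Proposition 8, we may assume that f preserves a nonempty sphere system S. Every diffeomorphism of S² is isotopic to the identity or a reflection. So we may also assume that f acts on a product neighbourhood of S by a periodic isometry.

Let X be a component of M cut along S, with first-return map $f^r$. Cap its boundary spheres with balls, and extend the return map linearly over them. This gives a diffeomorphism $\hat f$ of a closed manifold $\hat X$.

The group $\pi_1\hat X=\pi_1X$ is a proper free factor of π₁M. By Grushko's theorem, it has smaller rank. It is also a retract of π₁M, so conjugacy length in π₁X is bounded by a constant times conjugacy length in π₁M. Hence $\hat f$ is subexponential, and by induction it is good.

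By Lemma 5, $f^r|X$ is good. By (R2) and Lemma 2, f is good. This completes the induction.

We can now prove the equivalences.

- **(c) ⇒ (d) and (e).** We have just shown that f is good. Apply Lemma 4 and then Lemma 1.
- **(e) ⇒ (a).** This is immediate.
- **(a) ⇒ (b).** A map with finite nonwandering set has zero entropy.
- **(d) ⇒ (b).** Suppose g preserves a Morse function φ. Compose g with the time-one map of a negative gradient flow of φ. The composition strictly decreases φ outside the finite critical set. So its nonwandering set is finite.
- **(b) ⇒ (c).** This is (T1). ∎

The Corollary follows. Condition (c) depends only on the outer automorphism, and it holds for f whenever it holds for a positive power. The inverse of a Morse–Smale diffeomorphism is Morse–Smale, which covers negative powers. Part 3 is the implication (a) ⇒ (e).
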